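\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\tensor}{\otimes}
\newcommand{\bref}[1]{\textbf{\ref{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{GThm}[subsection]{Growth theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Dfn}[subsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\begin{document}

\title[Subexponential growth of cohomology]{Subexponential growth of
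cohomology in logarithmic CFT and in finite tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every finite tensor category of characteristic zero, the dimension of
$\Ext^n$ between two given objects is at most $\exp(cn^\alpha)$ with
$\alpha<1$. This applies to all finite-dimensional complex Hopf algebras
and to all simple, self-contragredient, $C_2$-cofinite vertex operator
algebras without negative weights. The proof counts trivial composition
factors in braid group representations. We also show that every Yoneda
algebra in a finite tensor category satisfies a polynomial identity. Both
properties are predicted by the finite generation conjecture of Etingof
and Ostrik. It follows that Webb's theorem on Auslander--Reiten quivers
holds in all finite tensor categories of characteristic zero, that their
blocks of semisimple length three are never wild, and that the Hilbert
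series of a finite-dimensional complex Nichols algebra over a finite
group is a product of cyclotomic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

\noindent\textbf{1.0.}
The irreducible modules of a logarithmic conformal field theory have
extensions, and the spaces $\Ext^n$ between them govern the rest of the
representation category. For the triplet algebra $\mathcal W(p)$, Feigin,
Gainutdinov, Semikhatov, and Tipunin~\cite{FGST} proposed computing these
spaces through a Kazhdan--Lusztig correspondence with the restricted
quantum $s\ell(2)$. The correspondence has since been proved for the
abelian categories~\cite{NT} and, with the quantum group modified to a
quasi-Hopf algebra, for the braided tensor categories~\cite{GN,CLR}.

The answer found in~\cite{FGST} is small. In a nonsemisimple block, the
nonzero $\Ext^n$ between irreducible modules have dimension $n+1$, and the
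indecomposable modules are classified by the Kronecker quiver with two
arrows. The theory of finite-dimensional algebras does not explain this.
With three arrows, one obtains a self-injective algebra whose $\Ext^n$ grow
exponentially and whose classification problem is wild.

We ask whether exponential growth can occur in a logarithmic theory about
which nothing is known beyond the standard finiteness axioms. The question
cannot be passed to a quantum group, because a general theory does not
come with one. We show that the answer is no, and that the tensor product
alone is responsible.

\begin{Dfn}
Let $k$ be an algebraically closed field. A \emph{finite tensor category}
over $k$ is a rigid monoidal $k$-linear category with a simple unit $\one$
that is equivalent, as an abelian category, to the category of
finite-dimensional modules over a finite-dimensional
algebra~\cite{EO,EGNO}.
\end{Dfn}

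The representations of any finite-dimensional Hopf or quasi-Hopf algebra
form such a category.

\subsection{The finite generation problem}
Etingof and Ostrik~\cite{EO} conjectured that in every finite tensor
category the algebra $\Ext^\bullet(\one,\one)$ is finitely generated and
each $\Ext^\bullet(\one,N)$ is a finitely generated module over it. This is
known for finite group schemes~\cite{FS}, small quantum groups~\cite{GK},
large classes of pointed Hopf algebras with an abelian group of
grouplikes~\cite{MPSW,AAPW}, and some further examples~\cite{SV,NP}. The
proofs use the particular structure of the algebras in question. The
conjecture implies polynomial growth of $\Ext^n$. For a general category,
or even a general Hopf algebra, we know of no earlier bound other than the
exponential one, which holds for every finite-dimensional algebra.

We write $\ell(M)$ for the length of an object $M$. Our main result is the
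following.

\begin{GThm}\label{thm:main}
Let $\cC$ be a finite tensor category over an algebraically closed field of
characteristic zero. There are constants $c>0$ and $\alpha<1$ such that
\begin{equation*}
  \dim\Ext^n_{\cC}(M,N)\le \ell(M)\,\ell(N)\,\exp(c\,n^\alpha)
\end{equation*}
for all objects $M,N$ and all $n\ge1$. One can take
\begin{equation}\label{alpha}
  \alpha=\frac{\log D}{\log (2D)},
\end{equation}
where $D\ge2$ is any upper bound for the lengths $\ell(L\tensor L)$. Here
$L$ runs over the simple objects of the Drinfeld center of $\cC$, or of
$\cC$ itself if $\cC$ is braided.
\end{GThm}

McRae~\cite[Theorem~4.5]{McR} has proved that the grading-restricted
generalized modules of a simple, $\oZ_{\ge0}$-graded, self-contragredient,
$C_2$-cofinite vertex operator algebra form a (possibly nonsemisimple)
modular tensor category. In particular, they form a finite tensor category,
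and we obtain the answer to the question in~\textbf{1.0}.

\begin{Cor}\label{cor:voa}
The bound in~\bref{thm:main} holds in the category of grading-restricted
generalized modules of every simple, $\oZ_{\ge0}$-graded,
self-contragredient, $C_2$-cofinite vertex operator algebra.
\end{Cor}

The $C_2$ condition alone is not enough. The tensor product of the $E_8$
lattice algebra with the ring $R=\oC[x,y]/(x,y)^2$ is $C_2$-cofinite, its
module category is that of $R$, and $\dim\Ext^n_R(\oC,\oC)=2^n$.

The finite generation conjecture also predicts that Yoneda algebras are
close to commutative. The next theorem confirms this in every
characteristic.

\begin{Thm}\label{thm:PI}
For every object $M$ of a finite tensor category, the Yoneda algebra
$\Ext^\bullet(M,M)$ satisfies a polynomial identity. Consequently, if the
Yoneda algebra of the direct sum of the simple objects is finitely
generated as an algebra, then all $\dim\Ext^n(M,N)$ grow at most
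polynomially.
\end{Thm}

For the restricted quantum $s\ell(2)$, this algebra is generated in degrees
$0$ and $1$~\cite{FGST}.

The growth theorem is strong enough to constrain the indecomposable
objects. Following~\cite{FGST}, we call the Loewy length of an object its
\emph{semisimple length}. The \emph{separated quiver} of a block with simple
objects $L_i$ has two vertices $i$ and $i'$ for each $L_i$, and
$\dim\Ext^1(L_i,L_j)$ arrows from $i$ to $j'$.

\begin{Thm}\label{thm:indec}
Let $\cC$ be as in~\bref{thm:main}.
\begin{enumerate}
\item The tree class of every component of the stable Auslander--Reiten
  quiver of $\cC$ is a finite or infinite Dynkin diagram or a Euclidean
  diagram.
\item If the indecomposable projective objects of a block have semisimple
  length~$3$, then its separated quiver is a disjoint union of Dynkin and
  Euclidean quivers. The block is therefore of finite or tame
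  representation type.
\end{enumerate}
\end{Thm}

Part~(1) was proved by Webb~\cite{W} for finite groups; see~\cite{KZ} for
self-injective algebras under a polynomial growth assumption. Part~(2)
combines~\bref{thm:main} with an eigenvalue argument of Benson~\cite{B2}.
It shows that a classification of the kind found for $\mathcal W(p)$, where
the separated quiver consists of two Kronecker quivers, exists in every
block of that semisimple length.

Our last application concerns Nichols algebras, which appear in conformal
field theory as algebras of screening operators~\cite{ST}. In the known
finite-dimensional examples their Hilbert series factor into cyclotomic
polynomials. For diagonal braidings this follows from a PBW basis. Over
nonabelian groups it has been observed case by case and partially
explained~\cite{FK,LL}.

\begin{Thm}\label{thm:hilbert}
Let $H$ be a finite-dimensional Hopf algebra over an algebraically closed
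field $k$ of characteristic zero. Let $A=\bigoplus_{j\ge0}A_j$, with
$A_0=k$, be a finite-dimensional graded Hopf algebra in the category of
Yetter--Drinfeld $H$-modules. Then $\sum_j(\dim A_j)z^j$ is a product of
cyclotomic polynomials. In particular, this holds for every
finite-dimensional complex Nichols algebra over a finite group.
\end{Thm}

\subsection*{Notation}
The field $k$ has characteristic zero except in Sec.~\ref{sec:PI}. We
suppress associativity isomorphisms. The braid group on $n$ strands is
$B_n$, with generators $\sigma_1,\dots,\sigma_{n-1}$. For power series with
nonnegative coefficients, $F\preceq G$ denotes the coefficientwise
inequality.

\medskip

Section~\ref{sec:growth} contains the proof of the growth theorem, and
Sec.~\ref{sec:PI} the proof of~\bref{thm:PI}. The applications
\bref{thm:indec} and \bref{thm:hilbert} are derived in Sec.~\ref{sec:appl}.
Appendix~\ref{app} states the results on quivers that we use.

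\section{Proof of the growth theorem}\label{sec:growth}

Passing to the Drinfeld center, we may assume that the category is braided.
We then measure how much of $X^{\tensor n}$ consists of trivial composition
factors for $B_n$. In~\bref{sec:two}, we prove two inequalities for this
quantity. By the first, its exponential growth rate for any $X$ is at most
the largest rate $r$ attained by a simple object. By the second, the rate
for $X\tensor X$ is at least the square of the rate for~$X$. Together they
give $r^2\le r$, and we make this quantitative in~\bref{sec:estimate}.
In~\bref{sec:ext}, we find $\Ext^{2n}$ among the trivial composition
factors associated with one fixed object~$X$.

\subsection{Standard facts}\label{sec:facts}
We use the following properties of a finite tensor category~$\cC$, which
hold in every characteristic~\cite{EO,EGNO}.
\begin{enumerate}
\item[(T1)] The tensor product is exact in each argument, and a tensor
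  product with a projective factor is projective. Projective and injective
  objects coincide. We have $\Ext^n(M,N)\cong\Ext^n(\one,N\tensor M^*)$.
\item[(T2)] The Frobenius--Perron dimension, denoted by $d$, is additive on
  exact sequences, is multiplicative on tensor products, and is at least
  $1$ on simple objects. Hence
  $\dim\Hom(M,N)\le\ell(M)\ell(N)\le d(M)d(N)$.
\item[(T3)] The Drinfeld center $\cZ(\cC)$ is a braided finite tensor
  category. The forgetful functor $U:\cZ(\cC)\to\cC$ is exact and monoidal,
  takes projective objects to projective objects, and has a right
  adjoint~$I$.
\end{enumerate}
Applying $U$ to a projective resolution of $\one$ gives
\begin{equation}\label{center}
  \Ext^n_{\cC}(\one,N)\cong\Ext^n_{\cZ(\cC)}(\one,I(N)).
\end{equation}

\subsection{Objects with a group action}
Let $G$ be a group, possibly infinite. A \emph{$G$-object} is an object $M$
of $\cC$ together with a homomorphism $G\to\Aut(M)$. The $G$-objects form
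an abelian category in which every object has finite length.

Every simple $G$-object has the form $S\tensor L$, where $S$ is a simple
finite-dimensional $kG$-module and $L$ is a simple object of $\cC$. Indeed,
if $L$ is a simple subobject of a $G$-object $M$, then the evaluation
$\Hom(L,M)\tensor L\to M$ is a $G$-equivariant monomorphism. If $M$ is
simple, this is an isomorphism and $\Hom(L,M)$ is a simple module.

We call a composition factor $S\tensor L$ \emph{trivial} if $S$ is the
trivial module $k$, and set
\begin{equation*}
  t_G(M)=\sum d(L),
\end{equation*}
where the sum is over the trivial composition factors $k\tensor L$ of $M$,
with multiplicities. This number is additive on exact sequences and is at
most $d(M)$. For a finite-dimensional $kG$-module $W$, let $[W:k]$ be the
composition multiplicity of the trivial module. If $G$ acts trivially on
$Y$, then $t_G(W\tensor Y)=[W:k]\,d(Y)$.

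We count composition factors because taking invariants is not exact. The
braid group representations below are generally not semisimple.

\begin{lemma}\label{lem:t}
\begin{enumerate}
\item For a homomorphism $H\to G$ and a $G$-object $M$, we have
  $t_G(M)\le t_H(M)$.
\item For a $G$-object $M$ and a $G'$-object $M'$, we have
  \[t_{G\times G'}(M\tensor M')=t_G(M)\,t_{G'}(M').\]
\item For a subgroup $H\subset G$ of finite index and an $H$-object $M$, we
  have \[t_G(\Ind_H^GM)=t_H(M).\]
\item For a $G$-object $M$ and any object $N$, we have
  \[[\Hom(M,N):k]\le t_G(M)\,d(N).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A composition factor that is trivial for $G$ is trivial for $H$.

(2) By exactness of the tensor product, we may assume that $M=S\tensor L$
and $M'=S'\tensor L'$ are simple. Because $k$ is algebraically closed,
$S\tensor S'$ is a simple $(G\times G')$-module. It is trivial if and only
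if both $S$ and $S'$ are, and $d(L\tensor L')=d(L)d(L')$.

(3) Induction is exact, so we may assume that $M=S\tensor L$ is simple. Let
$G_0\subset H$ be a normal subgroup of finite index in $G$. By Clifford's
theorem, $S$ is semisimple over $G_0$. The restriction of $\Ind_H^GS$ to
$G_0$ is a direct sum of conjugates of $S$, and is therefore semisimple as
well. Averaging a projection over $G/G_0$, which is possible in
characteristic zero, shows that $\Ind_H^GS$ is semisimple over $G$. Hence
\begin{equation*}
  [\Ind_H^GS:k]=\dim\Hom_G(\Ind_H^GS,k)=\dim\Hom_H(S,k)=[S:k].
\end{equation*}

(4) The functor $\Hom(-,N)$ is left exact. A composition series of $M$
therefore gives a filtration of $\Hom(M,N)$ whose subquotients embed in the
modules $S^*\tensor\Hom(L,N)$, one for each composition factor
$S\tensor L$. Only the trivial factors contribute to the multiplicity
of~$k$. Each contributes at most $\dim\Hom(L,N)\le d(L)d(N)$.
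\end{proof}

\subsection{Two inequalities}\label{sec:two}
From here through~\bref{prop:ext}, the category $\cC$ is braided. The
braiding makes $X^{\tensor n}$ a $B_n$-object, and we set
\begin{equation*}
  t_n(X)=t_{B_n}(X^{\tensor n}),\qquad
  F_X(z)=\sum_{n\ge0}t_n(X)\,z^n.
\end{equation*}
Then $t_0(X)=1$, $t_1(X)=d(X)$, and $t_n(X)\le d(X)^n$. In a symmetric
category, $t_n(X)$ is the dimension of the $n$th symmetric power of $X$,
and the next lemma becomes a familiar equality.

\begin{lemma}\label{lem:sum}
If $0\to X'\to X\to X''\to0$ is exact, then $F_X\preceq F_{X'}F_{X''}$.
Hence $F_X\preceq\prod F_L$, where the product is over the composition
factors $L$ of $X$, with multiplicities.
\end{lemma}

\begin{proof}
Let $Y_a\subset X^{\tensor n}$ be the sum of the subobjects obtained by
replacing $a$ of the factors with $X'$. By naturality of the braiding,
\begin{equation*}
  X^{\tensor n}=Y_0\supset Y_1\supset\dots\supset Y_{n+1}=0
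\end{equation*}
is a filtration by $B_n$-subobjects. By exactness of the tensor product,
$Y_a/Y_{a+1}$ is the direct sum of the $\binom na$ tensor products with $a$
factors $X'$ and $b=n-a$ factors $X''$. The group $B_n$ acts on this sum
through the braidings of $X'$ and $X''$, and permutes the summands
transitively. Therefore,
\begin{equation*}
  Y_a/Y_{a+1}\cong\Ind_{B_{a,b}}^{B_n}
  \bigl((X')^{\tensor a}\tensor (X'')^{\tensor b}\bigr),
\end{equation*}
where $B_{a,b}$ is the preimage of $S_a\times S_b$ under $B_n\to S_n$. This
subgroup has finite index and contains $B_a\times B_b$. Parts (3), (1),
and (2) of~\bref{lem:t}, in that order, give
\begin{equation*}
  t_{B_n}(Y_a/Y_{a+1})
  =t_{B_{a,b}}\bigl((X')^{\tensor a}\tensor (X'')^{\tensor b}\bigr)
  \le t_a(X')\,t_b(X'').
\end{equation*}
It remains to sum over $a$.
\end{proof}

\begin{lemma}\label{lem:double}
For every $X$, we have
$F_X(z)\preceq\bigl(1+d(X)z\bigr)F_{X\tensor X}(z^2)$.
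\end{lemma}

\begin{proof}
Doubling every strand defines a homomorphism
\begin{equation*}
  B_m\to B_{2m},\qquad
  \sigma_i\mapsto\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}.
\end{equation*}
By the hexagon axioms, the resulting action of $B_m$ on
$X^{\tensor 2m}=(X\tensor X)^{\tensor m}$ is the one given by the braiding
of $X\tensor X$. Hence $t_{2m}(X)\le t_m(X\tensor X)$ by~\bref{lem:t}(1).
Restricting from $B_{2m+1}$ to $B_{2m}\times B_1$ and
using~\bref{lem:t}(2) gives $t_{2m+1}(X)\le d(X)\,t_{2m}(X)$.
\end{proof}

\subsection{The estimate for trivial composition factors}
\label{sec:estimate}
We now use that there are finitely many simple objects.

\begin{prop}\label{prop:t}
Let $D\ge2$ satisfy $\ell(L\tensor L)\le D$ for all simple $L$, and define
$\alpha$ by~\eqref{alpha}. For every $X$, there is a constant $c_X$ such
that $t_n(X)\le\exp(c_Xn^\alpha)$ for all $n\ge1$.
\end{prop}

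\begin{proof}
Let $\delta$ be the largest value of $d$ on simple objects, and set
$b=\log(1+\delta)$ and $s_0=\log(2\delta)$. For $s>0$, define
\begin{equation*}
  \Phi(s)=\max_{L\text{ simple}}\log F_L(e^{-s})\in[0,\infty].
\end{equation*}
Because $t_n(L)\le\delta^n$, we have $\Phi(s)\le\log2\le b$ for $s\ge s_0$.

We apply~\bref{lem:double} to a simple object $L$, and then~\bref{lem:sum}
to $L\tensor L$. This gives $\Phi(s)\le b+D\,\Phi(2s)$ for every $s>0$.
Because $D\ge2$, it follows that
\begin{equation}\label{recursion}
  \Phi(s)+b\le D\bigl(\Phi(2s)+b\bigr).
\end{equation}
For $0<s\le s_0$, let $j\ge0$ be the least integer with $2^js\ge s_0$. Then
$2^j\le2s_0/s$. With $\beta=\log_2D$, we apply~\eqref{recursion} $j$ times
and obtain
\begin{equation*}
  \Phi(s)\le2b\,D^j\le2bD\,(s_0/s)^\beta.
\end{equation*}
In particular, every $F_L$ converges in the open unit disk.

For an arbitrary $X$, Lemma~\bref{lem:sum} now gives
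\begin{equation*}
  t_n(X)\le e^{ns}F_X(e^{-s})
  \le\exp\bigl(ns+2bD\,\ell(X)\,(s_0/s)^\beta\bigr).
\end{equation*}
We take $s=s_0\,n^{-1/(\beta+1)}$. Because $\beta/(\beta+1)=\alpha$, the
claim follows with $c_X=s_0+2bD\,\ell(X)$.
\end{proof}

\subsection{Extensions as trivial composition factors}\label{sec:ext}
We fix an exact sequence
\begin{equation}\label{two-step}
  0\to X\to P_1\to P_0\xrightarrow{\ \varepsilon\ }\one\to0
\end{equation}
with $P_0$ and $P_1$ projective. The next argument uses the symmetry of a
tensor power of a resolution, as in the construction of Steenrod powers and
of the Evens norm~\cite{Ev}.

\begin{prop}\label{prop:ext}
For $X$ as in~\eqref{two-step}, every object $N$, and every $n\ge1$, we have
\begin{equation*}
  \dim\Ext^{2n}(\one,N)\le t_n(X)\,d(N).
\end{equation*}
\end{prop}

\begin{proof}
Let $K$ be the complex $X\to P_1\to P_0$, in homological degrees $2,1,0$.
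By (T1), the map $\varepsilon^{\tensor n}:K^{\tensor n}\to\one$ is a
quasi-isomorphism. This gives an exact sequence
\begin{equation}\label{long}
  0\to X^{\tensor n}\to Q_{2n-1}\to\dots\to Q_0\to\one\to0.
\end{equation}
Each $Q_j$ is a sum of tensor products with at least one factor $P_0$ or
$P_1$, and is therefore projective. Hence the iterated connecting map
\begin{equation*}
  \partial:\Hom(X^{\tensor n},N)\to\Ext^{2n}(\one,N)
\end{equation*}
is surjective.

The braiding of $\cC$, multiplied by $(-1)^{pq}$ on $K_p\tensor K_q$, is a
chain automorphism of $K\tensor K$. Applied to the factors $i$ and $i+1$,
it gives a chain automorphism of $K^{\tensor n}$. This automorphism induces
the identity on $\one$, because the braiding is natural and the braiding of
$\one$ with itself is the identity. On $X^{\tensor n}$, it acts as
$\sigma_i$, with no sign because $X$ sits in an even degree.

Connecting maps are natural for morphisms of the sequence~\eqref{long}, so
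$\partial(f\circ\sigma_i)=\partial(f)$ for all $f$ and $i$. Thus
$\Ext^{2n}(\one,N)$ is a quotient of the $B_n$-module
$\Hom(X^{\tensor n},N)$ on which $B_n$ acts trivially. Its dimension is at
most $[\Hom(X^{\tensor n},N):k]$, and~\bref{lem:t}(4) applies.
\end{proof}

\begin{proof}[Proof of~\bref{thm:main}]
First let $\cC$ be braided. For each $N$, Propositions~\bref{prop:t}
and~\bref{prop:ext} give a bound of the required form for
$\Ext^{2n}(\one,N)$. If $N'$ is the cokernel of an embedding of $N$ into an
injective object, then $\Ext^{2n+1}(\one,N)\cong\Ext^{2n}(\one,N')$ for
$n\ge1$. Hence, for each $N$, there is a constant $c_N$ with
\begin{equation}\label{unit-bound}
  \dim\Ext^n(\one,N)\le\exp(c_Nn^\alpha),\qquad n\ge1.
\end{equation}
For an arbitrary $\cC$, we apply this to $\cZ(\cC)$ and use~\eqref{center},
which gives~\eqref{unit-bound} in $\cC$.

Let $c$ be the largest of the constants $c_{L'\tensor L^*}$ over the finitely
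many pairs of simple objects $L,L'$. By (T1),
$\dim\Ext^n(L,L')\le\exp(cn^\alpha)$. The general statement follows because
$\dim\Ext^n$ is subadditive on short exact sequences in each argument.
\end{proof}

\section{Proof of Theorem~\ref{thm:PI}}\label{sec:PI}

In this section, $k$ has any characteristic. The argument compares $n!$
with an exponential. This is Regev's codimension method~\cite{R}, which was
applied to algebras with a Hopf algebra action in~\cite{BL}. A similar
comparison in braided categories underlies the rigidity theorems
in~\cite{EP,McR}.

\subsection{Algebras in a braided category}
The bounded derived category of a finite tensor category is monoidal, and is
braided if the original category is. For an algebra $A$ with multiplication
$m$, the space $\Ext^\bullet(\one,A)$ is an algebra with the product
$fg=m\circ(f\tensor g)$.

\begin{lemma}\label{lem:PI}
Let $A$ be an algebra in a braided finite tensor category. If
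$n!>2^nd(A)^{n+1}$, then $\Ext^\bullet(\one,A)$ satisfies a nonzero
multilinear identity of degree $n$.
\end{lemma}

\begin{proof}
For $\pi\in S_n$, choose a braid that takes the strand in position $\pi(i)$
to position $i$ for each $i$. Let $m_\pi:A^{\tensor n}\to A$ be the action
of this braid followed by the $n$-fold multiplication.

Let $f_i:\one\to A[p_i]$ be homogeneous classes, and let
$J=\{i: p_i\text{ is odd}\}$. The braiding is natural in the derived
category, and on shifts of $\one$ it is the Koszul sign. Hence
\begin{equation*}
  f_{\pi(1)}\cdots f_{\pi(n)}
  =\epsilon_J(\pi)\,m_\pi\circ(f_1\tensor\dots\tensor f_n),
\end{equation*}
where the sign $\epsilon_J(\pi)$ depends only on $J$ and $\pi$. Consider the
linear equations
\begin{equation*}
  \sum_{\pi\in S_n}a_\pi\,\epsilon_J(\pi)\,m_\pi=0,
  \qquad J\subset\{1,\dots,n\},
\end{equation*}
for the $n!$ scalars $a_\pi$. By (T2), they impose at most $2^nd(A)^{n+1}$
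conditions, so there is a nonzero solution. For this solution,
$\sum_\pi a_\pi f_{\pi(1)}\cdots f_{\pi(n)}=0$ for all homogeneous $f_i$,
and hence for all $f_i$ by multilinearity.
\end{proof}

\subsection{Yoneda algebras}
Let $M$ be an object of an arbitrary finite tensor category~$\cC$. Then
$A=M\tensor M^*$ is an algebra, and the isomorphism
$\Ext^\bullet(M,M)\cong\Ext^\bullet(\one,A)$ respects products. Because $I$
is right adjoint to a monoidal functor, $I(A)$ is an algebra in $\cZ(\cC)$
and the counit $UI(A)\to A$ is an algebra map. The
isomorphism~\eqref{center} is given by applying $U$ and composing with the
counit, so it respects products as well. Thus
$\Ext^\bullet_{\cC}(M,M)\cong\Ext^\bullet_{\cZ(\cC)}(\one,I(A))$ as algebras,
and~\bref{lem:PI} proves the first assertion of~\bref{thm:PI}.

A finitely generated algebra with a polynomial identity has finite
Gelfand--Kirillov dimension~\cite[Ch.~10]{KL}. Suppose that the Yoneda
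algebra of the sum of the simple objects is generated by a
finite-dimensional graded subspace $W$, which we take to contain the whole
component of degree zero. The component of degree $n$ then lies in
$W^{2n+1}$, so its dimension is bounded by a polynomial in $n$. By
subadditivity, the same holds for every $\Ext^n(M,N)$. \qed

\section{Indecomposable objects and Hilbert series}\label{sec:appl}

\subsection{The Auslander--Reiten quiver}
We prove~\bref{thm:indec}(1) by constructing a subadditive function. For
finite groups, such a function can be obtained from a periodic module
(see~\cite{B1}). Here we obtain it by averaging.

The category $\cC$ is the module category of a self-injective algebra. The
$n$th term of a minimal projective resolution of $M$ contains the projective
cover of a simple object $L$ exactly $\dim\Ext^n(M,L)$ times, and dually for
injective resolutions. By~\bref{thm:main}, the lengths of the syzygies
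$\Omega^nM$ therefore grow subexponentially as $n\to\pm\infty$.
By~\bref{app:AR}, $\ell(\tau^nM)=\ell(\Omega^{2n}M)$ for the
Auslander--Reiten translation $\tau$. Hence, for $M$ without projective
summands, the sum
\begin{equation*}
  w_z(M)=\sum_{n\in\oZ}z^{|n|}\,\ell(\tau^nM)
\end{equation*}
is finite for $\frac12\le z<1$. It satisfies
\begin{equation}\label{shift}
  z\,w_z(M)\le w_z(\tau M)\le z^{-1}w_z(M).
\end{equation}
For an indecomposable nonprojective $M$, let $E(M)$ be the middle term of
the almost split sequence ending in $M$, with its projective summands
removed. Then $E(\tau^nM)\cong\tau^nE(M)$, and therefore
\begin{equation}\label{subadd}
  w_z(E(M))\le w_z(M)+w_z(\tau M).
\end{equation}

Let $\Theta$ be a component of the stable quiver, and fix $M_0\in\Theta$. If
there is an arrow $N\to M$ in $\Theta$, then $w_z(N)\le3w_z(M)$
by~\eqref{shift} and~\eqref{subadd}. There is then also an arrow
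$\tau M\to N$, which gives $w_z(M)\le2w_z(\tau M)\le6w_z(N)$. For each
$M\in\Theta$, the ratio $w_z(M)/w_z(M_0)$ thus stays in a compact subset of
$(0,\infty)$ as $z$ varies.

Because $\Theta$ is countable, there is a sequence $z\to1$ along which all
these ratios converge. Their limit $f$ is a positive function on $\Theta$,
which we extend additively to direct sums. It satisfies $f(\tau M)=f(M)$
by~\eqref{shift}, and $f(E(M))\le2f(M)$ by~\eqref{subadd}. The criterion
in~\bref{app:AR} completes the proof. \qed

\subsection{Blocks of semisimple length $3$}
We prove~\bref{thm:indec}(2), adapting the argument given in~\cite{B2} for
weakly symmetric algebras. Let $e$ be the matrix with the entries
$e_{ij}=\dim\Ext^1(L_i,L_j)$, and let $\lambda$ be its spectral radius. The
projective cover of $L_i$ has the radical layers
\begin{equation*}
  L_i,\qquad\bigoplus_jL_j^{\oplus e_{ij}},\qquad L_{\nu(i)}
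\end{equation*}
for a permutation $\nu$. It is also the injective hull of $L_{\nu(i)}$, so
$e_{ij}=e_{j,\nu(i)}$. It follows that $e_{ij}=e_{\nu(i),\nu(j)}$, and that
$e^T=e\Pi$ for a permutation matrix $\Pi$ commuting with~$e$. Hence
$ee^T=e^2\Pi$ has spectral radius $\lambda^2$. The graph of the separated
quiver has the adjacency matrix
$\left(\begin{smallmatrix}0&e\\e^T&0\end{smallmatrix}\right)$, whose spectral
radius is therefore $\lambda$. By~\bref{app:sep}, it suffices to show that
$\lambda\le2$.

Choose a nonzero nonnegative vector $u$ with $eu=\lambda u$. By averaging,
we may assume that $u_{\nu(i)}=u_i$. We extend $u(L_i)=u_i$ to a function
that is additive on exact sequences. Take a simple $L$ with $u(L)>0$, set
$M_n=\Omega^nL$, and define
\begin{equation*}
  a_n=u(M_n/\rad M_n)=\sum_iu_i\dim\Ext^n(L,L_i),\qquad
  r_n=u(\rad M_n).
\end{equation*}
On the three layers of the projective cover $P$ of $M_n$, the function $u$
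takes the values $a_n$, $\lambda a_n$, and $a_n$. The exact sequence
$0\to M_{n+1}\to P\to M_n\to0$ gives
\begin{equation*}
  a_{n+1}+r_{n+1}=(\lambda+1)a_n-r_n.
\end{equation*}
Because $M_{n+1}\subset\rad P$, we have $\rad M_{n+1}\subset\rad^2P$, and
so $r_{n+1}\le a_n$. Also $r_0=0$. Hence
$a_{n+1}\ge\lambda a_n-a_{n-1}$, where $a_{-1}=0$. If $\lambda>2$,
induction gives $a_{n+1}\ge(\lambda-1)a_n$ for all $n$. This is exponential
growth, contrary to~\bref{thm:main}. \qed

\begin{rem}
In particular, $\dim\Ext^1(L_i,L_j)\le2$ in every such block. The
two-dimensional extension spaces found in~\cite{FGST} are as large as
semisimple length~$3$ allows.
\end{rem}

\subsection{Hilbert series}
We prove~\bref{thm:hilbert}. The last step is a standard use of Kronecker's
theorem in the theory of graded rings (cf.~\cite{SZ}).

The bosonization $\widetilde A=A\#H$ is an ordinary finite-dimensional Hopf
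algebra, and is free over $A$ on either side. Therefore,
\begin{equation*}
  \Ext^n_A(k,k)\cong\Ext^n_{\widetilde A}(\widetilde A\tensor_Ak,\,k),
\end{equation*}
and the dimension $b_n$ of this space grows subexponentially
by~\bref{thm:main}.

The $n$th term of a minimal graded free resolution of $k$ over $A$ is
$A\tensor T_n$, where $T_n$ has dimension $b_n$ and lies in degrees at least
$n$. Writing $h$ for Hilbert series, we have the identity of formal series
\begin{equation*}
  h_A(z)\sum_{n\ge0}(-1)^nh_{T_n}(z)=1.
\end{equation*}
For $|z|<1$, we have $|h_{T_n}(z)|\le b_n|z|^n$. The sum therefore converges
to a holomorphic function in the open unit disk, and $h_A$ has no zeros
there.

Because $h_A(0)=1$, the polynomial $z^{\deg h_A}h_A(1/z)$ is monic with
integer coefficients. Its roots are nonzero and lie in the closed unit disk.
By Kronecker's theorem, they are roots of unity. As $h_A(1)\ne0$, it follows
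that $h_A$ is a product of cyclotomic polynomials. \qed

\section{Conclusions}

Exponential growth of cohomology does not occur in any logarithmic theory
covered by~\bref{cor:voa}, or for any finite-dimensional complex Hopf
algebra. The proof needs no free-field realization, PBW basis, or
Kazhdan--Lusztig-dual quantum group.

We have not proved the finite generation conjecture, and we obtain
polynomial growth only under the hypothesis in~\bref{thm:PI}.
By~\bref{prop:ext}, polynomial growth in general would follow from a
polynomial bound on $t_n(X)$. By~\bref{lem:sum}, it would suffice to find
such a bound for simple $X$. This is a question about braid group
representations, with no resolutions involved.

The proof of the growth theorem uses characteristic zero at exactly one
point, the averaging in~\bref{lem:t}(3). That statement fails in
characteristic $p$, and we make no claim about subexponential growth there.

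\appendix

\section{Quivers}\label{app}

\subsection{Auslander--Reiten components}\label{app:AR}
Let $\Lambda$ be a finite-dimensional self-injective $k$-algebra. Its
Auslander--Reiten translation $\tau$ is the composition of $\Omega^2$ with
the Nakayama functor. The latter is an exact autoequivalence, so it preserves
lengths and commutes with $\Omega$~\cite{ARS}.

By Riedtmann's theorem, a component $\Theta$ of the stable Auslander--Reiten
quiver is a quotient of the translation quiver $\oZ T$ for a valued tree $T$,
called its \emph{tree class}. Suppose that $\Theta$ carries a positive
$\tau$-invariant function $f$ with $f(E(M))\le2f(M)$ for all $M$. Then $T$ is
a finite or infinite Dynkin diagram or a Euclidean diagram. This is the
criterion of Happel, Preiser, and Ringel (see~\cite[Ch.~4]{B1}).

The criterion is often stated for rational-valued functions, but real values
are allowed. Indeed, $f$ induces a positive function on $T$. Its restriction
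to any finite connected subgraph is a positive vector $v$ with $Cv\ge0$,
where $C$ is the Cartan matrix of the subgraph. By Vinberg's
theorem~\cite[Theorem~4.3]{Kac}, each such subgraph is Dynkin or Euclidean,
and this forces $T$ to be of the stated form.

\subsection{Separated quivers}\label{app:sep}
Suppose that all indecomposable projective modules of the self-injective
algebra $\Lambda$ have semisimple length~$3$. Every nonprojective
indecomposable module is then a module over $\Lambda/\rad^2\Lambda$. The
assignment $M\mapsto(M/\rad M,\rad M)$ is a bijection from the nonsimple
indecomposable modules of this quotient to the nonsimple indecomposable
representations of the separated quiver~\cite[Ch.~X]{ARS}.

A finite connected graph without loops has spectral radius at most $2$ if and
only if it is a Dynkin or Euclidean diagram of type $A$, $D$, or $E$,
including the Kronecker diagram $\widetilde A_1$. The corresponding quivers
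are of finite and tame representation type, respectively
(see~\cite[Ch.~4]{B1}).

\begin{thebibliography}{MPSW}
\footnotesize

\bibitem[AAPW]{AAPW} N.~Andruskiewitsch, I.~Angiono, J.~Pevtsova, and
S.~Witherspoon, \emph{Cohomology rings of finite-dimensional pointed Hopf
algebras over abelian groups}, Res. Math. Sci. 9 (2022).

\bibitem[ARS]{ARS} M.~Auslander, I.~Reiten, and S.O.~Smal\o,
\emph{Representation Theory of Artin Algebras}, Cambridge Univ. Press, 1995.

\bibitem[BL]{BL} Yu.~Bahturin and V.~Linchenko, \emph{Identities of algebras
with actions of Hopf algebras}, J. Algebra 202 (1998).

\bibitem[B1]{B1} D.J.~Benson, \emph{Representations and Cohomology I},
Cambridge Univ. Press, 1991.

\bibitem[B2]{B2} D.J.~Benson, \emph{Resolutions over symmetric algebras with
radical cube zero}, J. Algebra 320 (2008).

\bibitem[CLR]{CLR} T.~Creutzig, S.~Lentner, and M.~Rupert, \emph{An algebraic
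theory for logarithmic Kazhdan--Lusztig correspondences}, arXiv:2306.11492.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, and V.~Ostrik,
\emph{Tensor Categories}, Amer. Math. Soc., 2015.

\bibitem[EO]{EO} P.~Etingof and V.~Ostrik, \emph{Finite tensor categories},
Mosc. Math. J. 4 (2004).

\bibitem[EP]{EP} P.~Etingof and D.~Penneys, \emph{Rigidity of non-negligible
objects of moderate growth in semisimple braided categories},
arXiv:2412.17681.

\bibitem[Ev]{Ev} L.~Evens, \emph{The Cohomology of Groups}, Oxford Univ.
Press, 1991.

\bibitem[FGST]{FGST} B.L.~Feigin, A.M.~Gainutdinov, A.M.~Semikhatov, and
I.Yu.~Tipunin, \emph{Kazhdan--Lusztig correspondence for the representation
category of the triplet $W$-algebra in logarithmic CFT},
arXiv:math/0512621.

\bibitem[FK]{FK} S.~Fomin and A.N.~Kirillov, \emph{Quadratic algebras, Dunkl
elements, and Schubert calculus}, in: Advances in Geometry, Birkh\"auser,
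1999.

\bibitem[FS]{FS} E.M.~Friedlander and A.~Suslin, \emph{Cohomology of finite
group schemes over a field}, Invent. Math. 127 (1997).

\bibitem[GN]{GN} T.~Gannon and C.~Negron, \emph{Quantum $SL(2)$ and
logarithmic vertex operator algebras at $(p,1)$-central charge},
arXiv:2104.12821.

\bibitem[GK]{GK} V.~Ginzburg and S.~Kumar, \emph{Cohomology of quantum groups
at roots of unity}, Duke Math. J. 69 (1993).

\bibitem[K]{Kac} V.G.~Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed.,
Cambridge Univ. Press, 1990.

\bibitem[KZ]{KZ} O.~Kerner and D.~Zacharia, \emph{Auslander--Reiten theory for
modules of finite complexity over self-injective algebras}, Bull. London
Math. Soc. 43 (2011).

\bibitem[KL]{KL} G.R.~Krause and T.H.~Lenagan, \emph{Growth of Algebras and
Gelfand--Kirillov Dimension}, revised ed., Amer. Math. Soc., 2000.

\bibitem[LL]{LL} S.~Lentner and A.~Lochmann, \emph{Factorization of graded
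traces on Nichols algebras}, Axioms 6 (2017).

\bibitem[MPSW]{MPSW} M.~Mastnak, J.~Pevtsova, P.~Schauenburg, and
S.~Witherspoon, \emph{Cohomology of finite-dimensional pointed Hopf
algebras}, Proc. London Math. Soc. 100 (2010).

\bibitem[McR]{McR} R.~McRae, \emph{Rigidity for pivotal braided r-categories
of moderate growth and applications to vertex operator algebras},
arXiv:2611.17732.

\bibitem[NT]{NT} K.~Nagatomo and A.~Tsuchiya, \emph{The triplet vertex
operator algebra $W(p)$ and the restricted quantum group at root of unity},
arXiv:0902.4607.

\bibitem[NP]{NP} C.~Negron and J.~Plavnik, \emph{Cohomology of finite tensor
categories: duality and Drinfeld centers}, Trans. Amer. Math. Soc. 375
(2022).

\bibitem[R]{R} A.~Regev, \emph{Existence of identities in $A\otimes B$},
Israel J. Math. 11 (1972).

\bibitem[ST]{ST} A.M.~Semikhatov and I.Yu.~Tipunin, \emph{The Nichols algebra
of screenings}, arXiv:1101.5810.

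\bibitem[SV]{SV} D.~\c{S}tefan and C.~Vay, \emph{The cohomology ring of the
12-dimensional Fomin--Kirillov algebra}, Adv. Math. 291 (2016).

\bibitem[SZ]{SZ} D.R.~Stephenson and J.J.~Zhang, \emph{Growth of graded
Noetherian rings}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[W]{W} P.J.~Webb, \emph{The Auslander--Reiten quiver of a finite
group}, Math. Z. 179 (1982).

\end{thebibliography}

\end{document}
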